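\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sn}{\mathfrak{S}}
\newcommand{\E}{\mathsf{E}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\defn}[1]{\emph{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The Lehrer--Solomon Conjecture]
{Normal Reflection Subgroups\\ and the Lehrer--Solomon Conjecture}
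\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lehrer and Solomon conjectured in 1986 that the cohomology of the hyperplane
complement of a finite Coxeter group is a sum of representations induced from
linear characters of centralizers, one for each conjugacy class. We prove the
conjecture in the two remaining types, $B$ and $D$, along with its refinement by
Douglass, Pfeiffer, and R\"ohrle. Both types are cases of a weighted decomposition
for all the groups $G(m,e,n)$, which we obtain by summing over their cosets in
$G(m,1,n)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Coxeter Groups}
Let $W$ be a finite Coxeter group with complexified reflection representation $V$,
and let $M_W\subset V$ be the complement of its reflecting hyperplanes. Brieskorn
showed that the Betti numbers of $M_W$ are the elementary symmetric functions of
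the exponents of $W$~\cite{Bri}. By the formula of Shephard--Todd and
Solomon~\cite{ST,Sol}, the same numbers count group elements according to their
fixed spaces:
\begin{equation}\label{eq:count}
\dim H^p(M_W)=\#\{w\in W : \codim V^w=p\}.
\end{equation}
The group acts by conjugation on the set on the right, but the resulting
permutation representation differs from $H^p(M_W)$ already for $\Sn_3$. Lehrer and
Solomon proved that for symmetric groups the discrepancy disappears when each orbit
is twisted by a linear character of its stabilizer. They conjectured that the same
is true for every $W$~\cite[Conjecture~1.6]{LS}. We complete the proof of their
conjecture. Throughout, cohomology has complex coefficients and $Z_W(w)$ is the
centralizer of $w$.

\begin{theorem}\label{thm:LS}
Let $W$ be a finite Coxeter group. There are linear characters $\xi_w$ of the
groups $Z_W(w)$ such that for every $p$
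\[
H^p(M_W)\simeq\bigoplus_{w}\Ind_{Z_W(w)}^W\xi_w,
\]
where $w$ runs over representatives of the conjugacy classes with $\codim V^w=p$.
\end{theorem}

Douglass, Pfeiffer, and R\"ohrle refined the conjecture so as to decompose the
regular representation at the same time, and proved the refinement for symmetric
groups and in rank two~\cite{DPR14,DPR12}. With Bishop, they then verified the
Lehrer--Solomon conjecture by computer for all groups of rank at most
eight~\cite{BDPR1,BDPR2,BDPR3}. This is the closest earlier work, and we rely on it
for $H_3,H_4,F_4,E_6,E_7,E_8$. The paper~\cite{BDPR3} also proposes formulas for
the characters of the classical groups, which it expects to hold in every rank. To
our knowledge, types $B_n$ and $D_n$ have remained open for $n\geq9$. Other
decompositions in type $B$ were found by Douglass~\cite{Dou} for the cohomology,
and by Douglass and Tomlin~\cite{DT} for the group algebra. We prove the conjecture
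and its refinement in types $B_n$ and $D_n$ for all $n$, with explicit characters
and without a computer.

\subsection{Complex Reflection Groups}
\label{sec:introcomplex}
Equation~\eqref{eq:count} fails for a general complex reflection group
$G\subset\GL(V)$. Orlik and Solomon repaired it by giving each element the
\defn{weight}
\[
\wt(w):=\prod_{\lambda\neq1}\frac{1-\bar\lambda}{1-\lambda}
=(-1)^{\codim V^w}\det(w)^{-1},
\]
where $\lambda$ runs over the eigenvalues of $w$. They proved that $\dim H^p(M_G)$
is the sum of the weights of the elements with
$\codim V^w=p$~\cite[Theorems~3.3 and~4.8]{OS}. In a Coxeter group all weights
equal $1$, so the following equivariant form of their formula contains
Theorem~\ref{thm:LS}. We identify representations with their characters.

\begin{theorem}\label{thm:complex}
Let $G$ be a complex reflection group with no irreducible factor among
$G_{24},G_{25},G_{26},G_{27},G_{29},G_{31},G_{32},G_{33},G_{34}$. There are linear
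characters $\xi_w$ of the groups $Z_G(w)$ such that for every $p$
\begin{equation}\label{eq:graded}
H^p(M_G)=\sum_{w}\wt(w)\,\Ind_{Z_G(w)}^G\xi_w,
\end{equation}
where $w$ runs over representatives of the conjugacy classes with $\codim V^w=p$.
\end{theorem}

We do not decide whether \eqref{eq:graded} holds for the nine excluded groups, none
of which is a Coxeter group.

\subsection{Normal Reflection Subgroups}
Arreche and Williams refined the Orlik--Solomon formula in the presence of a normal
reflection subgroup~\cite[Theorem~1.4]{AW}. Their argument, which builds
on~\cite{BLM}, attaches a twisted generating series to each coset. The individual
terms of that series need not match the individual group elements, but the total
over a coset is correct.

We apply this idea to characters. We regard $G=G(m,e,n)$ as a normal reflection
subgroup of $\Gamma=G(m,1,n)$, define $\xi_w$ for every $w\in\Gamma$, and evaluate
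the sum in~\eqref{eq:graded} over each coset of $G$. The cosets are separated by
the characters of the cyclic reflection group $\Gamma/G$. Twisting by one of these
characters gives an infinite product, and the $\xi_w$ are chosen so that all of
these products collapse.

The result holds for each summand $A_X$ of the cohomology attached to a flat $X$
(see Section~\ref{sec:background}). We write $N_\Gamma(X)$ for the setwise
stabilizer of $X$.

\begin{theorem}\label{thm:main}
Let $G=G(m,e,n)\trianglelefteq\Gamma=G(m,1,n)$, and let $\xi_w$ be the characters
of Definition~\ref{def:xi}. For every flat $X$ of $G$ we have the identity of
characters of $N_\Gamma(X)$
\begin{equation}\label{eq:flat}
A_X=\sum_{w}\wt(w)\,\Ind_{Z_\Gamma(w)}^{N_\Gamma(X)}\xi_w,
\end{equation}
where $w$ runs over representatives of the $N_\Gamma(X)$-classes in
$\{w\in G:V^w=X\}$. If $e<m$, the corresponding sum over any other coset of $G$ in
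$\Gamma$ is zero.
\end{theorem}

Types $B_n$ and $D_n$ are the cases $(m,e)=(2,1)$ and $(2,2)$. Passing to $\Gamma$
is useful even if one only cares about $D_n$, because the stabilizer of a flat in
$D_n$ can act on a parabolic subgroup $D_j$ through $B_j$.

\subsection{Organization}
Section~\ref{sec:background} collects facts about the cohomology of hyperplane
complements. In Section~\ref{sec:family} we define the characters $\xi_w$ and
compute the characters induced from a single cycle. Theorems~\ref{thm:LS},
\ref{thm:complex}, and~\ref{thm:main} are proved in Section~\ref{sec:proofs}.
Section~\ref{sec:descent} deduces the conjecture of Douglass, Pfeiffer, and
R\"ohrle in types $B$ and $D$, and Section~\ref{sec:examples} contains examples.

\section{Cohomology of Reflection Arrangements}
\label{sec:background}

\subsection{Brieskorn's Decomposition}
Let $\mathcal{A}$ be a finite set of linear hyperplanes in $V$, and let
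$A=\bigoplus_pA^p$ be the cohomology ring of its complement. A \defn{flat} is an
intersection of members of $\mathcal{A}$, the empty intersection being $V$. The
following facts are due to Brieskorn and to Orlik and Solomon.

\begin{theorem}[{\cite[Chapters 3 and 5]{OT}}]\label{thm:facts}
Let $\Gamma\subset\GL(V)$ be a finite group permuting $\mathcal{A}$.
\begin{enumerate}[(i)]
\item The ring $A$ is generated by a basis $\{\omega_H : H\in\mathcal{A}\}$ of
$A^1$, and $g\omega_H=\omega_{gH}$ for $g\in\Gamma$.
\item For a flat $X$ of codimension $p$, let $A_X$ be the span of the products
$\omega_{H_1}\cdots\omega_{H_p}$ with $H_1\cap\dots\cap H_p=X$. Then
$A^p=\bigoplus_{\codim X=p}A_X$, and $A_X$ is identified with the degree $p$
cohomology of the complement of the hyperplanes containing $X$.
\item If $\mathcal{A}\neq\emptyset$, the derivation $\omega_H\mapsto1$ makes $A$ an
exact complex. Hence $\sum_p(-1)^pA^p=0$ as a character of $\Gamma$.
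\end{enumerate}
\end{theorem}

When $\mathcal{A}$ is the set of reflecting hyperplanes of a complex reflection
group $G$, every fixed space $V^w$ with $w\in G$ is a flat~\cite[Chapter 6]{OT}.

\subsection{Passing to a Normal Subgroup}
Let $G$ be a complex reflection group that is normal in a finite group
$\Gamma\subset\GL(V)$. A choice of linear characters $\xi_w$ of $Z_\Gamma(w)$ for
class representatives $w$ extends uniquely to all of their conjugates by the rule
$\xi_{gwg^{-1}}(ghg^{-1})=\xi_w(h)$. We always use this extension.

\begin{lemma}\label{lem:restrict}
If \eqref{eq:flat} holds for every flat of $G$, then it also holds with $G$ in
place of $\Gamma$, and \eqref{eq:graded} holds for $G$. In both cases the
characters are the restrictions of the $\xi_w$ to $Z_G(w)$.
\end{lemma}

\begin{proof}
By the formula for an induced character, \eqref{eq:flat} says that for
$g\in N_\Gamma(X)$
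\begin{equation}\label{eq:pointwise}
\tr(g\,|\,A_X)=\sum_{\substack{w\in G,\ V^w=X\\ wg=gw}}\wt(w)\,\xi_w(g).
\end{equation}
Restricting to $g\in N_G(X)$ gives the first claim. If $w$ commutes with $g$, then
$g$ stabilizes the flat $V^w$. So summing \eqref{eq:pointwise} over the $g$-stable
flats of codimension $p$ gives the value of \eqref{eq:graded} at $g$.
\end{proof}

\section{The Infinite Family $G(m,e,n)$}
\label{sec:family}

Fix $m\geq1$ and a divisor $e$ of $m$. Let $\zeta=\exp(2\pi i/m)$ and
$C=\langle\zeta\rangle$. The group $\Gamma_n=G(m,1,n)$ consists of the monomial
$n\times n$ matrices with non-zero entries in $C$. Its subgroup $G(m,e,n)$ consists
of those for which the product of these entries is an $(m/e)$-th root of unity. The
reflecting hyperplanes of $G(m,e,n)$ are the $z_i=cz_j$ for $i\neq j$ and $c\in C$,
together with the $z_i=0$ if $e<m$. Let $\epsilon:\Gamma_n\to\{\pm1\}$ be the sign
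of the underlying permutation.

\subsection{Cycles and Centralizers}
The \defn{color} of a cycle of $w\in\Gamma_n$ is the product of the matrix entries
along it. The class of $w$ is determined by the numbers $r_{k,c}$ of cycles of
length $k$ and color $c$. Let $w_{k,c}\in\Gamma_k$ be a single cycle of color $c$,
taken to be a permutation matrix when $c=1$. Its characteristic polynomial is
$T^k-c$, so that $w_{k,c}^k=c$ and
\begin{equation}\label{eq:weights}
\wt(w_{k,c})=-c^{-1}\quad(c\neq1),\qquad \wt(w_{k,1})=1.
\end{equation}
It fixes a line if $c=1$, and it fixes only $0$ otherwise.

The centralizer $Z_{k,c}$ of $w_{k,c}$ in $\Gamma_k$ is abelian of order $mk$, and
is generated by $w_{k,c}$ and the scalar matrices $C$. A character $\psi$ of
$Z_{k,c}$ is therefore the same as a pair $(\chi,\eta)$, where $\chi=\psi|_C$ and
$\eta=\psi(w_{k,c})$ satisfy $\eta^k=\chi(c)$. If $w$ is a block sum of the
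matrices $w_{k,c}$, then
\[
Z_{\Gamma_n}(w)=\prod_{k,c}Z_{k,c}\wr\Sn_{r_{k,c}}.
\]
For a representation $U$ of a group $K$, we write $U^{[r]}$ for the representation
$U^{\otimes r}\otimes\sgn$ of $K\wr\Sn_r$, where $\sgn$ is the sign character of
$\Sn_r$.

\subsection{The Characters}
Let $\pi(c)$ be the set of primes $\ell$ such that $c$ is not an $\ell$-th power in
$C$. Each of these primes divides $m$.

\begin{definition}\label{def:xi}
Define characters $\psi_{k,c}=(\chi,\eta)$ of $Z_{k,c}$ as follows.
\begin{enumerate}[(a)]
\item If $e<m$, let $k'$ be the largest divisor of $k$ that is prime to every
$\ell\in\pi(c)$. Take $\chi=1$ and $\eta=\exp(2\pi i/k')$.
\item If $e=m$, write $c=\zeta^a$ with $0\leq a<m$, and let $q$ be the product of
the primes that divide $k$ but not $a$. Take
\[
\chi(z)=\chi_c(z):=z^a\qquad\text{and}\qquad
\eta=\exp\Bigl(2\pi i\,\frac{a^2+qm}{mk}\Bigr).
\]
\end{enumerate}
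For a block sum $w\in\Gamma_n$ as above, set
\[
\xi_w:=\epsilon\cdot\bigotimes_{k,c}\psi_{k,c}^{[r_{k,c}]}.
\]
\end{definition}

In both cases $\psi_{k,1}$ is trivial on $C$ and sends $w_{k,1}$ to
$\exp(2\pi i/k)$.

\subsection{The Characteristic Map}
We work with formal power series over $\CC$ in variables $x_{k,c}$ of degree $k$,
for $k\geq1$ and $c\in C$; compare~\cite[Chapter I, Appendix B]{Mac}. For
$g\in\Gamma_n$ let $x_g=\prod x_{k,c}^{r_{k,c}}$ record its cycles. For a class
function $f$ on a subgroup $K\subset\Gamma_n$, set
\[
\ch f:=\frac1{|K|}\sum_{g\in K}f(g)\,x_g.
\]
Then $\ch f=\ch\Ind_K^{\Gamma_n}f$, the map $\ch$ is injective on class functions
of $\Gamma_n$, and it takes outer tensor products to products.

Let $\Psi_j$ be the $\CC$-algebra map $x_{k,c}\mapsto x_{jk,c}$. For $u\in\CC$ and
a series $F$ without constant term, define
\[
\E(u,F):=\exp\Bigl(-\sum_{j\geq1}\frac{u^j}{j}\Psi_j(F)\Bigr).
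\]
This takes sums in $F$ to products. The map $F\mapsto\E(1,F)$ is injective, since
the lowest terms of $\log\E(1,F)$ are those of $-F$.

\begin{lemma}\label{lem:wreath}
If $U$ is a representation of $K\subset\Gamma_k$, then
$\sum_{r\geq0}(-u)^r\ch U^{[r]}=\E(u,\ch U)$.
\end{lemma}

\begin{proof}
Consider an element of $K\wr\Sn_r\subset\Gamma_{kr}$ lying over $\sigma\in\Sn_r$. A
$j$-cycle of $\sigma$ with cycle product $h\in K$ contributes a factor
$(-1)^{j-1}\tr(h\,|\,U)$ to its trace and a factor $\Psi_j(x_h)$ to its monomial.
Averaging over $K^r$ thus gives a factor $(-1)^{j-1}\Psi_j(\ch U)$ for each
$j$-cycle of $\sigma$. Now apply the exponential formula for the cycle index of
$\Sn_r$.
\end{proof}

\subsection{Inducing from One Cycle}
Set
\[
R_c:=\sum_{k\geq1}\ch\psi_{k,c}
\qquad\text{and}\qquad
y_{d,b}:=-\log(1-x_{d,b}).
\]
For a function $f$ on $C$ and a character $\theta$ of $C$, write
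$\hat f(\theta)=\sum_{b\in C}f(b)\theta(b)$. We denote by $\mu$ and $\phi$ the
functions of M\"obius and Euler, by $d_\ell$ the $\ell$-part of an integer $d$, and
by $[\,\cdot\,]$ the truth value of a statement.

\begin{lemma}\label{lem:cycle}
We have $R_c=\sum_{d\geq1}\sum_{b\in C}\gamma_c(d,b)\,y_{d,b}/d$, where the Fourier
transform of $\gamma_c(d,\cdot)$ at a character $\theta$ of order $o$ is given as
follows.
\begin{enumerate}[(a)]
\item If $e<m$, then
$\hat\gamma_c(d,\theta)=\prod_{\ell\in\pi(c)}f^+_\ell(d_\ell)
\prod_{\ell\notin\pi(c)}f^-_\ell(d_\ell)$, where
\[
f_\ell^+(\ell^i)=[o_\ell\mid \ell^i]\,\mu(o_\ell)\frac{\phi(\ell^i)}{\phi(o_\ell)}
\qquad\text{and}\qquad
f_\ell^-(\ell^i)=[o_\ell\mid \ell^i]\,\mu(\ell^i).
\]
\item If $e=m$, then $\hat\gamma_c(d,\theta)=[\chi_c\theta^d=1]\,\mu(d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each element of $Z_{k,c}$ is uniquely of the form $z\,w_{k,c}^{sk/d}$, with
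$z\in C$, $d\mid k$, $0\leq s<d$, and $\gcd(s,d)=1$. Its cycles all have length $d$
and its $d$-th power is the scalar $z^dc^s$, so its monomial is
$x_{d,z^dc^s}^{k/d}$. Therefore
\[
\ch\psi_{k,c}=\frac1k\sum_{d\mid k}\sum_{b\in C}\gamma(d,b)\,x_{d,b}^{k/d},
\]
with coefficients satisfying
\[
\hat\gamma(d,\theta)
=\frac1m\sum_{z,s}\chi(z)\,\eta^{sk/d}\,\theta(z^dc^s)
=[\chi\theta^d=1]\sum_s\kappa^s,
\qquad \kappa:=\eta^{k/d}\theta(c).
\]
Suppose that $\chi\theta^d=1$. Then $\kappa^d=1$, and the last sum is a Ramanujan
sum, equal to $\mu(\delta)\phi(d)/\phi(\delta)$ where $\delta$ is the order of
$\kappa$. We compute $\delta$.

In case (a) the condition $\chi\theta^d=1$ means that $o\mid d$. If
$\ell\in\pi(c)$, the order of $\eta$ is prime to $\ell$. The $\ell$-component of
$c$ generates the Sylow $\ell$-subgroup of $C$, and so $\delta_\ell=o_\ell$. If
$\ell\notin\pi(c)$, the $\ell$-component of $\eta^{k/d}$ has order $d_\ell$. Since
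$c$ is an $\ell$-th power, the $\ell$-component of $\theta(c)$ is trivial or has
order less than $o_\ell\leq d_\ell$, and so $\delta_\ell=d_\ell$. This gives the
formula in (a).

In case (b) write $\theta(z)=z^h$, so that $a+hd=mv$ for an integer $v$. Then
\[
\kappa=\exp\Bigl(2\pi i\Bigl(\frac{a^2+qm}{md}+\frac{ah}{m}\Bigr)\Bigr)
=\exp\Bigl(2\pi i\,\frac{av+q}{d}\Bigr).
\]
Let $\ell$ be a prime dividing $d$. If $\ell\mid a$, then $\ell\nmid q$. If
$\ell\nmid a$, then $\ell\mid q$, and $\ell\nmid v$ because $mv\equiv a\pmod\ell$.
Either way $\ell\nmid av+q$. Hence $\delta=d$, which gives the formula in (b).

In both cases $\gamma(d,b)$ does not depend on the multiple $k$ of $d$. Summing
over $k$ completes the proof.
\end{proof}

\section{Proofs of the Main Theorems}
\label{sec:proofs}

We call the left-hand side of \eqref{eq:flat} the \defn{cohomology side} and the
right-hand side the \defn{centralizer side}. We will show that at the flat $X=0$
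their generating series satisfy the same equation.

\subsection{The Cohomology Side}
For a flat $X$ of $G(m,e,n)$, some number $j$ of coordinates vanish on $X$. The
others fall into blocks of coordinates that are proportional on $X$. After applying
an element of $\Gamma_n$, the coordinates within each block are equal on $X$. If
there are $r_k$ blocks of size $k$, then $\dim X=\sum_kr_k$ and
\begin{equation}\label{eq:stabilizer}
N_{\Gamma_n}(X)=\Gamma_j\times\prod_k(C\times\Sn_k)\wr\Sn_{r_k}.
\end{equation}
The numbers $j$ and $r_k$ determine the orbit of $X$. They occur for a flat of
$G(m,e,n)$ exactly when $j+\sum_kkr_k=n$ and $0$ is a flat of $G(m,e,j)$.

Let $P_j$ be the $\Gamma_j$-module $A_{0}\otimes\epsilon$ belonging to the flat $0$
of $G(m,e,j)$. We put $P_j=0$ if $0$ is not a flat, and $P_0=\CC$. Let
$Q_k=H^{k-1}(M_{\Sn_k})\otimes\sgn$, regarded as a module for
$C\times\Sn_k\subset\Gamma_k$ on which $C$ acts trivially. Set
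\[
P:=\sum_{j\geq0}\ch P_j\qquad\text{and}\qquad Q:=\sum_{k\geq1}\ch Q_k.
\]

\begin{lemma}\label{lem:kunneth}
As modules for the group \eqref{eq:stabilizer},
$A_X\otimes\epsilon\simeq P_j\otimes\bigotimes_kQ_k^{[r_k]}$.
\end{lemma}

\begin{proof}
The hyperplanes containing $X$ are those of $G(m,e,j)$ in the vanishing coordinates
and those of $\Sn_k$ in each block of size $k$. By Theorem~\ref{thm:facts}(ii) and
the K\"unneth formula, $A_X$ is the graded tensor product of the top cohomology
groups of these arrangements. The scalars on a block fix each of its hyperplanes,
and so act trivially. Exchanging two blocks of size $k$ introduces the sign
$(-1)^{k-1}$ in the graded tensor product, while $\epsilon$ takes the value
$(-1)^k$ on the exchange. The product of these two signs is $-1$.
\end{proof}

\begin{proposition}[Cohomology side]\label{prop:cohomology}
We have
\[
P\cdot\E(1,Q)=
\begin{cases}
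1&\text{if }e<m,\\
1-\frac1m\sum_{b\in C}x_{1,b}&\text{if }e=m.
\end{cases}
\]
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:wreath} and~\ref{lem:kunneth}, the degree $n$ part of the
left-hand side is
\[
\ch\Bigl(\sum_p(-1)^{n-p}A^p\otimes\epsilon\Bigr),
\]
where $A$ belongs to $G(m,e,n)$. By Theorem~\ref{thm:facts}(iii) this vanishes
unless there are no reflecting hyperplanes. The exceptions are $n=0$, which gives
$1$, and $n=1$ with $e=m$, which gives minus the characteristic of the trivial
character of $\Gamma_1$.
\end{proof}

\begin{remark}
This way of computing Whitney homology goes back to Stanley and
Sundaram~\cite{Sta,Sun94}. The character values on the cohomology side are known
from work of Hanlon, Lehrer, and Henderson~\cite{Han,Leh,Hen}. What remains is to
match them with the centralizer side.
\end{remark}

\subsection{The Centralizer Side}
For an integer $t$, define the \defn{twisted series}
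\[
\Phi_t:=\prod_{c\in C}\E(c^{t-1},R_c).
\]
By Lemma~\ref{lem:cycle} and the identity $\Psi_j(y_{d,b})=y_{jd,b}$, we have
$\log\Phi_t=-\sum_{N,b}S(N,b)\,y_{N,b}/N$, where
\begin{equation}\label{eq:S}
\hat S(N,\theta)=\sum_{jd=N}\ \sum_{c\in C}c^{(t-1)j}\,\hat\gamma_c(d,\theta).
\end{equation}

\begin{proposition}[Centralizer side, $e=m$]\label{prop:equal}
If $e=m$, then $\Phi_t=1-x_{1,\zeta^{1-t}}$ for every $t$.
\end{proposition}

\begin{proof}
Put $b=\zeta^{1-t}$, so that $c^{t-1}=\chi_c(b)^{-1}$. For each $d$ there is exactly
one $c$ with $\chi_c=\theta^{-d}$. Hence Lemma~\ref{lem:cycle}(b) gives
\[
\hat S(N,\theta)=\theta(b)^N\sum_{d\mid N}\mu(d)=[N=1]\,\theta(b).
\]
By Fourier inversion, $\log\Phi_t=-y_{1,b}$.
\end{proof}

\begin{proposition}[Centralizer side, $e<m$]\label{prop:less}
If $e<m$ and $\gcd(t,m)>1$, then $\Phi_t=1$.
\end{proposition}

\begin{proof}
Fix $N$ and $\theta$. For a prime $\ell$, let $C_\ell$ be the Sylow
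$\ell$-subgroup of $C$. Let $C_\ell^-$ be its subgroup of $\ell$-th powers and
$C_\ell^+=C_\ell\setminus C_\ell^-$. Thus $\ell\in\pi(c)$ exactly when the
$\ell$-component of $c$ lies in $C_\ell^+$. The power sums
\[
g_\ell^\pm(j):=\sum_{c\in C_\ell^\pm}c^{(t-1)j}
\]
depend only on $j_\ell$, since raising to a power prime to $\ell$ permutes each of
the sets $C_\ell^\pm$. By Lemma~\ref{lem:cycle}(a), the sum \eqref{eq:S} therefore
factors over the primes:
\[
\hat S(N,\theta)=\prod_\ell\ \sum_{jd=N_\ell}
\bigl(g_\ell^+(j)f_\ell^+(d)+g_\ell^-(j)f_\ell^-(d)\bigr).
\]

Choose a prime $\ell$ dividing $\gcd(t,m)$. We show that its factor is zero. Let
$\mathcal{F}^\pm=\sum_if_\ell^\pm(\ell^i)Y^i$ and
$\mathcal{G}^\pm=\sum_ig_\ell^\pm(\ell^i)Y^i$. The factor is a coefficient of
$\mathcal{G}^+\mathcal{F}^++\mathcal{G}^-\mathcal{F}^-$.

Write $|C_\ell|=\ell^s$ with $s\geq1$. As $t-1$ is prime to $\ell$, the sum of
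$c^{(t-1)\ell^i}$ over a cyclic group of order $\ell^r$ is $\ell^r[i\geq r]$. Hence
\[
\mathcal{G}^-=\frac{(\ell Y)^{s-1}}{1-Y},\qquad
\mathcal{G}^++\mathcal{G}^-=\frac{(\ell Y)^{s}}{1-Y},
\]
so that $\mathcal{G}^+=-(1-\ell Y)\,\mathcal{G}^-$. On the other hand,
\[
(\mathcal{F}^-,\mathcal{F}^+)=
\begin{cases}
\bigl(1-Y,\ \frac{1-Y}{1-\ell Y}\bigr)&\text{if }o_\ell=1,\\[3pt]
\bigl(-Y,\ \frac{-Y}{1-\ell Y}\bigr)&\text{if }o_\ell=\ell,\\[3pt]
(0,\ 0)&\text{if }\ell^2\mid o_\ell,
\end{cases}
\]
so that $\mathcal{F}^-=(1-\ell Y)\,\mathcal{F}^+$ in every case. It follows that
$\mathcal{G}^+\mathcal{F}^++\mathcal{G}^-\mathcal{F}^-=0$. Thus
$\hat S(N,\theta)=0$ for all $N$ and $\theta$, and $\log\Phi_t=0$.
\end{proof}

\begin{remark}
Proposition~\ref{prop:equal} is a character version of the
Poincar\'e--Birkhoff--Witt theorem for a free Lie algebra graded by the characters
of $C$. For $m=2$ it is close to the decomposition of the group algebra
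in~\cite{DT}. Characters of cyclic groups whose order omits a prescribed set of
primes, as in Definition~\ref{def:xi}(a), were used for symmetric groups by
Sundaram~\cite{Sun21}.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:main}}
We first recover the description of the top cohomology in type $A$
from~\cite{Sta,LS}.

\begin{lemma}\label{lem:typeA}
We have $Q_k\simeq\Ind_{Z_{k,1}}^{C\times\Sn_k}\psi_{k,1}$ for every $k$. In
particular $Q=R_1$.
\end{lemma}

\begin{proof}
Since $C$ acts trivially on both sides, we may assume that $m=e=1$. Then $P=1$, and
Propositions~\ref{prop:cohomology} and~\ref{prop:equal} give
$\E(1,Q)=1-x_{1,1}=\E(1,R_1)$. Hence $Q=R_1$. Now compare the terms of degree $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with the elements that fix only $0$, and treat all ranks together. For
$b\in C$, let
\[
P^{(b)}:=\sum_{j\geq0}\ \sum_{w}\wt(w)\ch(\epsilon\,\xi_w).
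\]
Here $w$ runs over the classes of $\Gamma_j$ that have no cycle of color $1$ and
whose product of colors $c(w)$ satisfies $c(w)^{m/e}=b^{m/e}$. The last condition
selects one coset of $G(m,e,j)$, namely the trivial coset when $b=1$. Its indicator
function is $\frac1e\sum_t(c(w)/b)^t$, with $t$ running over the $e$ multiples of
$m/e$ in $\{0,\dots,m-1\}$.

By \eqref{eq:weights}, a cycle of color $c\neq1$ contributes the factor $-c^{t-1}$
to $\wt(w)\,c(w)^t$. So Definition~\ref{def:xi} and Lemma~\ref{lem:wreath} give
\[
P^{(b)}=\frac1e\sum_tb^{-t}\prod_{c\neq1}\E(c^{t-1},R_c).
\]
Multiplying by $\E(1,Q)=\E(1,R_1)$, we obtain
\begin{equation}\label{eq:cosets}
P^{(b)}\cdot\E(1,Q)=\frac1e\sum_tb^{-t}\,\Phi_t .
\end{equation}

Suppose that $e<m$. Every $t$ in \eqref{eq:cosets} is divisible by $m/e>1$, so
Proposition~\ref{prop:less} applies. The right-hand side is then $1$ for the
trivial coset and $0$ for the others. Suppose instead that $e=m$ and $b=1$. Then by
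Proposition~\ref{prop:equal} the right-hand side is
$1-\frac1m\sum_{c\in C}x_{1,c}$. The series $\E(1,Q)$ is invertible, so comparison
with Proposition~\ref{prop:cohomology} yields $P^{(1)}=P$ in both cases. It also
yields $P^{(b)}=0$ for the non-trivial cosets when $e<m$. In degree $j$, the first
identity reads
\begin{equation}\label{eq:top}
P_j=\sum_{w'}\wt(w')\,\Ind_{Z_{\Gamma_j}(w')}^{\Gamma_j}(\epsilon\,\xi_{w'}),
\end{equation}
where $w'$ runs over the $\Gamma_j$-classes in $G(m,e,j)$ that fix only $0$.

Now let $X$ be any flat, normalized as in \eqref{eq:stabilizer}. Two elements with
fixed space $X$ that are conjugate in $\Gamma_n$ are conjugate in
$N_{\Gamma_n}(X)$. So the classes of such elements are represented by the block
sums
\[
w=w'\oplus\bigoplus_kw_{k,1}^{\oplus r_k},
\]
where $w'$ runs over the classes of $\Gamma_j$ that fix only $0$. We have
$c(w)=c(w')$ and $\wt(w)=\wt(w')$, and
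\[
Z_{\Gamma_n}(w)=Z_{\Gamma_j}(w')\times\prod_kZ_{k,1}\wr\Sn_{r_k}.
\]
Induction commutes with outer tensor products and with the operation
$U\mapsto U^{[r]}$. Hence Lemma~\ref{lem:typeA} gives
\[
\Ind_{Z_{\Gamma_n}(w)}^{N_{\Gamma_n}(X)}(\epsilon\,\xi_w)
=\Ind_{Z_{\Gamma_j}(w')}^{\Gamma_j}(\epsilon\,\xi_{w'})
\otimes\bigotimes_kQ_k^{[r_k]}.
\]
Multiply by $\wt(w)$ and sum over the classes in $G(m,e,n)$. By \eqref{eq:top} and
Lemma~\ref{lem:kunneth} the result is $A_X\otimes\epsilon$, which proves
\eqref{eq:flat}. When $e<m$, summing over another coset gives $0$, because
$P^{(b)}=0$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:LS} and~\ref{thm:complex}}
It remains to treat the exceptional groups of rank two.

\begin{proposition}\label{prop:ranktwo}
Equation~\eqref{eq:graded} holds for $G_4,\dots,G_{22}$.
\end{proposition}

\begin{proof}
Take $\xi_w=1$ for the identity and for the reflections. An element $g$ commutes
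with a reflection exactly when it stabilizes its hyperplane. The reflections with a
given hyperplane are the non-identity elements of a cyclic group on which $\det$ is
faithful, so their weights add up to $1$. This proves \eqref{eq:graded} for
$p\leq1$. By Theorem~\ref{thm:facts}(iii), the case $p=2$ is then equivalent to
\begin{equation}\label{eq:ranktwo}
\sum_{w\in Z_G(g)}\det(w)^{-1}\xi_w(g)=0\qquad\text{for all }g\in G.
\end{equation}
If the center $Z$ of $G$ has order greater than $2$, then $\det$ is non-trivial on
$Z\subset Z_G(g)$. In this case \eqref{eq:ranktwo} holds with all $\xi_w$ trivial.

The only other groups are $G_4\simeq\SL_2(\mathbb{F}_3)$ and
$G_{12}\simeq\GL_2(\mathbb{F}_3)$; see~\cite[Chapter~6]{LT}. Here $|Z|=2$, and the
kernel of $\det$ is $Q_8$ and $\SL_2(\mathbb{F}_3)$, respectively. Call $g$
\defn{special} if $\det$ is trivial on $Z_G(g)$. The special elements are those of
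order $4$ in $G_4$ and those of order $3$ or $6$ in $G_{12}$. None of them is a
reflection. For special $g$, the group $Z_G(g)/Z$ has prime order $\ell$, equal to
$2$ and $3$ respectively. Moreover every element of $Z_G(g)\setminus Z$ is special,
with the same centralizer as $g$.

For special $w$, let $\xi_w$ be the character of $Z_G(w)/Z$ sending $wZ$ to
$\exp(2\pi i/\ell)$. Let all other $\xi_w$ be trivial. If $g$ is special, each
$\ell$-th root of unity occurs twice as a term of \eqref{eq:ranktwo}, so the sum is
zero. If $g$ is not special, then $\xi_w(g)=1$ for all $w\in Z_G(g)$, and the sum
is zero because $\det$ is non-trivial on $Z_G(g)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:LS} and~\ref{thm:complex}]
For a product of reflection groups, the cohomology is the tensor product of the
cohomologies, the centralizers are products, and the weights multiply. A trivial
summand of $V$ changes nothing. So it suffices to prove \eqref{eq:graded} for the
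irreducible groups in the Shephard--Todd classification~\cite{ST}.

The groups $G(m,e,n)$, which include the Coxeter groups of types $A$, $B$, $D$, and
$I_2(m)$, are covered by Theorem~\ref{thm:main} and Lemma~\ref{lem:restrict}. The
groups $G_4,\dots,G_{22}$ are covered by Proposition~\ref{prop:ranktwo}. For
$H_3,H_4,F_4,E_6,E_7,E_8$, the statement of Theorem~\ref{thm:LS} was proved
in~\cite{BDPR1,BDPR2,BDPR3}. The remaining groups are the nine excluded from
Theorem~\ref{thm:complex}.

In a Coxeter group the non-real eigenvalues come in conjugate pairs, so
$\det(w)=(-1)^{\codim V^w}$ and $\wt(w)=1$. Then \eqref{eq:graded} equates the
characters of the two representations in Theorem~\ref{thm:LS}.
\end{proof}

\section{The Descent Algebra}
\label{sec:descent}

Let $W$ be a finite Coxeter group. Bergeron, Bergeron, Howlett, and Taylor
constructed orthogonal idempotents in Solomon's descent algebra that are indexed by
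the $W$-orbits $[X]$ of flats and sum to $1$~\cite{BBHT}. These idempotents
decompose the regular representation as $\CC W=\bigoplus_{[X]}E_{[X]}$. Douglass,
Pfeiffer, and R\"ohrle conjectured that $E_{[X]}$ and
$A_{[X]}:=\bigoplus_{Y\in[X]}A_Y$ are induced from matching characters of
centralizers~\cite{DPR14}.

We use the following description of $E_{[X]}$, in which $\det_{V/X}$ is the
determinant character of $N_W(X)$ on $V/X$. In~\cite{Bra} the module $A_X$ appears
as Whitney homology.

\begin{theorem}[{\cite{Bra}}]\label{thm:brauner}
For every flat $X$ of a finite Coxeter group $W$,
\[
E_{[X]}\simeq\Ind_{N_W(X)}^W\bigl(A_X\otimes{\det}_{V/X}\bigr).
\]
\end{theorem}

We obtain their conjecture in the two infinite families where it was open.

\begin{corollary}\label{cor:DPR}
Let $W$ be of type $B_n$ or $D_n$. For $w\in W$, let $\rho_w$ be the linear
character $\xi_w\cdot\det_{V/V^w}$ of $Z_W(w)$. Then for every flat $X$
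\[
A_{[X]}\simeq\bigoplus_w\Ind_{Z_W(w)}^W\xi_w
\qquad\text{and}\qquad
E_{[X]}\simeq\bigoplus_w\Ind_{Z_W(w)}^W\rho_w,
\]
where $w$ runs over the conjugacy classes with $V^w\in[X]$. In particular,
$\CC W\simeq\bigoplus_w\Ind_{Z_W(w)}^W\rho_w$, with one summand for each conjugacy
class of $W$.
\end{corollary}

\begin{proof}
The classes of $W$ with $V^w\in[X]$ correspond to the $N_W(X)$-classes with
$V^w=X$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:restrict}, we have
$A_X\simeq\bigoplus_w\Ind_{Z_W(w)}^{N_W(X)}\xi_w$. Inducing to $W$ gives the first
isomorphism. Tensoring with $\det_{V/X}$ before inducing gives the second, by
Theorem~\ref{thm:brauner}.
\end{proof}

\section{Examples}
\label{sec:examples}

\subsection{Types $B$ and $D$}
Let $m=2$. For a negative $k$-cycle $w_{k,-1}$, the centralizer $Z_{k,-1}$ is the
cyclic group of order $2k$ that it generates. The value of $\psi_{k,-1}$ on this
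generator is a root of unity. In type $B$ its order is the odd part of $k$, and in
type $D$ its order is $2k$.

The two types need different characters already for $n=2$. Let $\chi$ be the
character of $B_2$ with kernel $D_2$. The top cohomology for $B_2$ is
$1+\epsilon+\chi$. The class of $-1$ contributes $1$, and the negative $2$-cycles
contribute $\epsilon+\chi$. No other choice is possible, since the characters
induced from linear characters of $Z_{2,-1}$ are $1+\epsilon\chi$,
$\epsilon+\chi$, and $V$. For $D_2\trianglelefteq B_2$, on the other hand, the top
cohomology is $\chi$, and it is contributed by $-1$ alone.

As a check in every rank, we compute the invariants in type $B_n$. By Frobenius
reciprocity, $\dim H^p(M_W)^W$ is the number of classes with $\codim V^w=p$ and
$\xi_w=1$. We have
\[
\xi_w(w_{k,1})=(-1)^{k-1}\exp(2\pi i/k)
\quad\text{and}\quad
\xi_w(w_{k,-1})=(-1)^{k-1}\exp(2\pi i/k'),
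\]
where $k'$ is the odd part of $k$. Exchanging two cycles of length $k$ and the same
color gives $(-1)^{k-1}$. So $\xi_w=1$ exactly when all cycles of $w$ have length
$1$, apart from at most one positive $2$-cycle. The Poincar\'e polynomial of
$M_W/W$ is therefore $1+2t+\dots+2t^{n-1}+t^n$, in agreement with~\cite{Bri}.

\subsection{The Cosets of $G(4,2,2)$ in $G(4,1,2)$}
Let $G=G(4,2,2)$, $\Gamma=G(4,1,2)$, and $X=0$. Let $\alpha$ and $\beta$ be the
permutation characters of $\Gamma$ on the two hyperplanes $z_i=0$ and on the four
hyperplanes $z_1=cz_2$. Let $\delta=\Ind_{Z_{2,i}}^\Gamma\epsilon$. The classes of
$\Gamma$ that fix only $0$ contribute as follows, where $(c,c')$ denotes a diagonal
matrix.
\[
\begin{array}{c|ccccc}
w\in G&(-1,-1)&(i,i)&(-i,-i)&(i,-i)&w_{2,-1}\\ \hline
\wt(w)&1&-1&-1&1&1\\
\Ind\xi_w&1&1&1&\alpha&\beta
\end{array}
\]
\[
\begin{array}{c|cccc}
w\notin G&(-1,i)&(-1,-i)&w_{2,i}&w_{2,-i}\\ \hline
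\wt(w)&i&-i&i&-i\\
\Ind\xi_w&\alpha&\alpha&\delta&\delta
\end{array}
\]
The trivial coset sums to $\alpha+\beta-1$, which is $H^2(M_G)$ by
Theorem~\ref{thm:facts}(iii). Every class in the other coset makes a non-zero
contribution, but the coset as a whole contributes $0$.

\end{document}
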